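\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\qed}{\hfill{\small Q.E.D.}\par\medskip}
\newcommand{\proof}{\noindent\textsc{Proof.} }
\newcommand{\proofof}[1]{\noindent\textsc{Proof of {#1}.} }
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ps}{\mathcal M}
\newcommand{\Sc}{\mathcal O}
\newcommand{\En}{\mathcal E}
\newcommand{\Va}{\mathcal V}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\cp}{Cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\cl}{cl}

\begin{document}

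\title{\textbf{A recurrence criterion for planar Lorentz gases}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study planar Lorentz gases whose scatterers have uniformly bounded
geometry and are otherwise arbitrary: no periodicity, randomness or
horizon condition is assumed. Join any two scatterers by a conductance
equal to the measure of the free flights between them. We prove that
the gas is recurrent if this network is recurrent, and totally
dissipative if it is not. The escape probabilities and the mean numbers
of returns of the two systems agree up to constant factors.

It follows that Lenci's i.i.d.\ ensemble is almost surely recurrent,
even when its finite-horizon hypothesis is dropped, and that a gas made
of concentric rings of radii $R_n$ is recurrent exactly when
$\sum 1/R_n=\infty$.
\end{abstract}

\section{Introduction}

In a planar Lorentz gas (LG) a point travels at unit speed among
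disjoint convex scatterers and bounces off them elastically. The natural
invariant measure is infinite, so Poincar\'e's theorem does not apply,
and the first thing to decide is whether the particle comes back.

For periodic configurations it does. This is due to Schmidt \cite{sch}
and Conze \cite{co} when the horizon is finite, and to Sz\'asz and
Varj\'u \cite{sv} when it is not. Without periodicity, Lenci showed that
a recurrent finite-horizon LG is ergodic \cite{l1}. In \cite{l2} he
introduced an ensemble of finite-horizon gases with i.i.d.\ cells,
proved that recurrence is Baire typical and obeys a zero-one law, and
conjectured that its probability is one. Topological results for
infinite horizon were obtained in \cite{t,lt}, and almost sure results
for tubes in \cite{cls,lt}. Recently Canestrari and Lenci \cite{cl}
deduced K-mixing from recurrence; their Remark 4.5 describes recurrence
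itself as largely open. See also \cite[\S5.6.3]{dl}.

\medskip

Here we determine which gases are recurrent, with no assumption on the
horizon. Consider the random walk on the scatterers obtained by
forgetting, at each collision, everything but the scatterer that was
hit. It is reversible, and its transition probabilities involve only one
flight. Our main result, Theorem \ref{thm-main}, says that \emph{the gas
is recurrent if and only if this walk is}. It compares the two systems
with constants that depend only on the shapes of the scatterers and on
their minimal distance. The statement is analogous to the
Hopf--Tsuji--Sullivan theorem for hyperbolic manifolds \cite{su}.

Both alternatives occur (Section \ref{sec-ex}). Every finite-horizon gas
is recurrent, which is stronger than the conjecture of \cite{l2}. So is
almost every gas with i.i.d.\ cells, whatever its horizon. On the other
hand, there are transient gases in which every half-line meets a
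scatterer. For concentric rings, gaps of size $\log R$ at distance $R$
give recurrence, and gaps of size $(\log R)^{1+\eps}$ do not. Our
hypotheses include a uniform bound on the derivative of the curvature,
which is automatic in the setting of the Baire theorem of \cite{l2}. We
make no claim about higher dimensions, or about ergodicity when the
horizon is infinite.

The proof is a quantitative Hopf argument. The fate of an orbit is
constant on stable manifolds. Its fluctuations along unstable manifolds
are martingale increments, whose squares add up to the escape flux
(Section \ref{sec-square}). Hopf chains at all scales turn this into a
Poincar\'e inequality (Section \ref{sec-hopf}), which implies the
theorem (Section \ref{sec-main}). The hyperbolic estimates must be
uniform in the horizon. They come from the fact that the reciprocal of
the free path has bounded variation along any diverging beam (Section
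\ref{sec-hyp}).

Growth lemmas, distortion bounds and matching along stable manifolds are
adapted from the theory of Sinai, Chernov, Young and Dolgopyat, as
presented in \cite{cm}. The use of martingales in dynamics goes back to
Gordin \cite{go}. Our Poincar\'e inequality plays the part that the
sector condition has for capacities of non-reversible Markov chains
\cite{gl}.

\section{Definitions and preliminary results}

An LG is a non-empty family $\{\Sc_\alpha\}$ of open, bounded, convex
subsets of $\R^2$ with $C^3$ boundary. Denoting by $r$ the
counterclockwise arc length and by $k$ the curvature, we always assume
that
\begin{equation}\label{geom}
0<k_m\le k\le k_M,\qquad |dk/dr|\le k'_M,\qquad
\dist(\Sc_\alpha,\Sc_\beta)\ge\tau_m>0\quad(\alpha\ne\beta).
\end{equation}
Thus the scatterers have bounded diameter, and each contains a disc of
radius $1/k_M$. Until Section \ref{sec-ex}, the letters $C,c$ and the
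symbols $O(\cdot)$, $\asymp$ refer to positive constants that depend
only on the four numbers in (\ref{geom}).

The phase space $\ps$ is the disjoint union of the cylinders
$\ps_\alpha=\partial\Sc_\alpha\times[0,\pi]$. Its points $x=(r,\ph)$ are
outgoing unit vectors, $\ph$ being the counterclockwise angle from the
tangent. We write $h(x)=\sin\ph$, and $\psi$ for the direction of the
velocity, so that $d\psi=k\,dr+d\ph$. The free path is
$\tau(x)\in[\tau_m,\infty]$. The billiard map $T$ is defined where
$\tau<\infty$ and preserves $d\mu=h\,dr\,d\ph$. The \emph{flight} of $x$
is the segment from the base point of $x$ to that of $Tx$. The
involution $\iota(r,\ph)=(r,\pi-\ph)$ preserves $\mu$ and conjugates $T$
to $T^{-1}$. For a set $A$ of scatterers,
$\ps_A=\bigcup_{\alpha\in A}\ps_\alpha$.

The gas is \emph{recurrent} if almost every point of every measurable
set returns to that set. It is \emph{totally dissipative} if almost
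every orbit hits each scatterer only finitely many times.

\begin{definition}
The \textbf{visibility network} of the gas has the scatterers as
vertices, with conductances
\[
c_{\alpha\beta}=\mu(\ps_\alpha\cap T^{-1}\ps_\beta),\qquad
c_{\alpha\infty}=\mu(\ps_\alpha\cap\{\tau=\infty\}).
\]
Its Dirichlet form and its capacity are
\begin{gather*}
\En(F)=\frac12\sum_{\alpha,\beta}c_{\alpha\beta}(F_\alpha-F_\beta)^2
+\sum_\alpha c_{\alpha\infty}F_\alpha^2,\\
\cp(o)=\inf\{\En(F)\mid F\mbox{ finitely supported},\ F_o=1\}.
\end{gather*}
\end{definition}

Time reversal gives $c_{\alpha\beta}=c_{\beta\alpha}$. The network is
connected, as one sees by following a generic segment from one scatterer
to another. Its random walk jumps from $\alpha$ to $\beta$ with
probability $c_{\alpha\beta}/\mu(\ps_\alpha)$ and is killed with the
remaining probability. The walk started at $o$ never returns with
probability $\cp(o)/\mu(\ps_o)$, and $\cp(o)$ vanishes either for all
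$o$ or for none \cite[Ch.~2]{lp}. In the first case the network is
called recurrent.

The following known facts will be used only qualitatively. We denote by
$\Lambda_n(x)$ the factor by which $T^n$ stretches the unstable
direction at $x$, lengths being measured by $|d\psi|$.

\begin{theorem}\label{thm-known}
Regard a periodic finite-horizon LG as a billiard on a torus.
\begin{itemize}
\item[(a)] $T$ is ergodic \emph{\cite[Ch.~6]{cm}}. The first hitting
time of any $\ps_\alpha$ has an exponential tail (by the large deviation
bound of \emph{\cite{ry}}, applied to $\one_{\ps_\alpha}$).
\item[(b)] The maximal unstable manifolds form a measurable partition.
The conditional measures of $\mu$ have densities $p$ with
$p(y)/p(x)=\lim_n\Lambda_n(T^{-n}x)/\Lambda_n(T^{-n}y)$
\emph{\cite[\S\S5.1--5.2]{cm}}.
\item[(c)] The holonomy $x\mapsto x'$ between two unstable manifolds,
along stable manifolds, is absolutely continuous, with Jacobian
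$\lim_n\Lambda_n(x)/\Lambda_n(x')$ \emph{\cite[\S5.8]{cm}}.
\end{itemize}
\end{theorem}

\section{The criterion}\label{sec-main}

\begin{theorem}\label{thm-main}
For every LG satisfying (\ref{geom}) and every scatterer $o$,
\begin{gather*}
\mu\{x\in\ps_o\mid x\mbox{ never returns to }\ps_o\}\asymp\cp(o),\\
\sum_{n\ge0}\mu(\ps_o\cap T^{-n}\ps_o)\asymp\frac1{\cp(o)}.
\end{gather*}
In particular, the gas is recurrent if its visibility network is
recurrent, and totally dissipative otherwise.
\end{theorem}

The heart of the matter is the next inequality, whose proof takes up
Sections \ref{sec-hyp}--\ref{sec-hopf}. Its constant depends neither on
the horizon nor on the number of scatterers.

\begin{proposition}\label{prop-poin}
Consider a finite-horizon billiard on a torus whose lift satisfies
(\ref{geom}). Fix a scatterer $o$ and a non-empty set $D$ of scatterers.
Let $N\ge1$ be the first hitting time of $\ps_D$, and set
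\[
u=\sum_{n=1}^N\one_{\ps_o}\circ T^n,\qquad
\Va=\int_{\ps_D}(u-\one_{\ps_o})^2\,d\mu .
\]
If $u_\beta$ and $u_{\alpha\beta}$ are the means of $u$ on $\ps_\beta$
and on $T\ps_\alpha\cap\ps_\beta$, then
\[
\sum_{\alpha,\beta}c_{\alpha\beta}(u_{\alpha\beta}-u_\beta)^2\le C\,\Va .
\]
\end{proposition}

\proofof{Theorem \ref{thm-main}}
Fix a finite set $A\ni o$. Let $\cp_A$ be the minimum of $\En(F)$ over
all $F$ supported in $A$ with $F_o=1$. Let $\Phi$ be the measure of the
points of $\ps_o$ whose orbit leaves $\ps_A$, possibly by an infinite
flight, before returning to $\ps_o$. Let $G$ be the integral over
$\ps_o$ of the number of visits to $\ps_o$ before leaving $\ps_A$, time
0 included. We claim that
\begin{equation}\label{finite}
\Phi\asymp\cp_A,\qquad G\asymp1/\cp_A .
\end{equation}

These three numbers depend only on the flights between scatterers of
$A$, so we may change the gas far from $A$. Let $\mathcal P$ be the gas
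of unit discs on a triangular lattice of spacing $2.1$; it has finite
horizon. Keep the original scatterers that meet a large disc containing
those of $A$. Insert very distant periodic copies of this cluster into
$\mathcal P$, clearing a disc around each copy. The result is a
finite-horizon billiard on a torus, in which no flight joins different
copies. It satisfies (\ref{geom}) with constants independent of $A$. By
Theorem \ref{thm-known}\emph{(a)}, $G$ and $\Va$ are finite.

We use Proposition \ref{prop-poin} with two choices of $D$. For both,
put $v=\one_{\ps_o}+u\,\one_{\ps\setminus\ps_D}$, so that $u=v\circ T$,
and let $b_\beta$ be the mean of $v$ on $\ps_\beta$. On each $\ps_\beta$
either $v$ or $v-u$ is constant, so the proposition holds for $v$ too.
Regard $F$ as a function on $\ps$. By invariance of $\mu$,
\[
\int F\,(v-u)\,d\mu=\int(F\circ T-F)\,v\circ T\,d\mu
=\sum_{\alpha,\beta}c_{\alpha\beta}(F_\beta-F_\alpha)\,v_{\alpha\beta}.
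\]
Replacing $v_{\alpha\beta}$ by $b_\beta$ and using the symmetry of
$c_{\alpha\beta}$, we obtain
\begin{equation}\label{identity}
\Big|\int F\,(v-u)\,d\mu-\En(F,b)\Big|\le C\sqrt{\En(F)\,\Va}.
\end{equation}

First take $D=A^c\cup\{o\}$. By time reversal $\Va=2\Phi$. Let $F$ be
the minimizer for $\cp_A$. It is harmonic off $D$ and equals $b$ on $D$,
so $\En(F,b)=\cp_A$. The integral in (\ref{identity}) equals $\Phi$.
Hence $\Phi\le C\cp_A$.

Now take $D=A^c$. Decomposing orbits into excursions from $\ps_D$, we
find
\[
\int_{\ps_D}u\,d\mu=\mu(\ps_o),\qquad
\int_{\ps_D}\frac{u(u+1)}2\,d\mu=G=b_o\,\mu(\ps_o),
\]
so $\Va\le2G$. For $F=b$ the integral in (\ref{identity}) equals $G$,
whence $\En(b)\le CG$. Since $\En(b)\ge b_o^2\cp_A$ and
$\mu(\ps_o)\asymp1$, this gives $G\le C/\cp_A$. Finally,
$\mu(\ps_D\cap\{u\ge1\})=\Phi$ by time reversal, so the Cauchy--Schwarz
inequality gives $\mu(\ps_o)^2\le2\Phi G$. The three bounds together
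prove (\ref{finite}).

Let $A$ increase to the set of all scatterers. The points of $\ps_o$
that never return to $\ps_o$ but stay forever in some $\ps_A$ form a
null set, because $\mu(\ps_A)<\infty$. So (\ref{finite}) becomes the
asserted pair of estimates. If the network is recurrent, the
first-return map to each $\ps_o$ is defined almost everywhere, and
Poincar\'e's theorem applies to it. Otherwise the number of returns to
each $\ps_o$ is integrable, hence almost everywhere finite.
\qed

\section{Hyperbolicity without a horizon}\label{sec-hyp}

From here to the end of Section \ref{sec-hopf} we work in the setting of
Proposition \ref{prop-poin}. Distances between scatterers are measured
in the lift to the plane.

\subsection{Expansion and distortion}

A \emph{u-curve} is an oriented piecewise $C^1$ curve, of length at most
a fixed large constant, whose tangent vectors lie within a small fixed
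angle of the quadrant $\{dr,d\ph\ge0\}$. It is \emph{narrow} if its
slope lies in $[k_m,k_M+2/\tau_m]$. The images of u-curves under $\iota$
are called \emph{s-curves}. We measure length on u-curves by $d\psi$,
which is uniformly equivalent to Euclidean length, and on s-curves by
time reversal.

For a u-vector put $f=h\,dr/d\psi$ and $R=\tau+f$. Then $|f|\le Ch$, and
$f\ge-\tau_m/4$ if the fixed angle is small. At distance $t$ along the
flight the beam has width $|t+f|\,d\psi$. Marking with the index 1 the
quantities at $Tx$, the mirror equation reads
\begin{equation}\label{mirror}
\Lambda:=\frac{d\psi_1}{d\psi}=1+\frac{2k_1R}{h_1}\asymp\frac\tau{h_1},
\qquad f_1=\frac R\Lambda,\qquad
\frac{d\ph_1}{dr_1}=k_1+\frac{h_1}R .
\end{equation}
So images of u-curves are narrow, and
$\Lambda\ge\Lambda_0:=1+k_m\tau_m$. We also write $\Lambda_n$ for the
$n$-step expansion along a given u-curve, and $\Lambda^s_n(x)$ for the
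factor by which $T^n$ contracts the stable direction at $x$. Since $\mu$
is invariant and the two directions are uniformly transversal,
\begin{equation}\label{area}
\Lambda_n^s(x)\asymp\Lambda_n(x)\,h(T^nx)/h(x).
\end{equation}

Suppose the flight of $x$ goes from $\Sc_\alpha$ to $\Sc_\beta$. For
$\gamma\ne\alpha,\beta$, let $\cl_\gamma(x)$ be its distance from
$\Sc_\gamma$. Define
\begin{align*}
d^+(x)&=\min\Big\{h(x),\ \frac{h(Tx)^2}{\tau(x)},\
\inf_\gamma\frac{\cl_\gamma(x)}{\dist(\Sc_\alpha,\Sc_\gamma)}\Big\},\\
d^-(Tx)&=\min\Big\{h(Tx),\ \frac{h(x)^2}{\tau(x)},\
\inf_\gamma\frac{\cl_\gamma(x)}{\dist(\Sc_\beta,\Sc_\gamma)}\Big\},
\end{align*}
so that $d^-=d^+\circ\iota$. Comparing the two expressions term by term
gives
\begin{equation}\label{dpm}
d^-(Tx)\le C\Lambda(x)\,d^+(x).
\end{equation}
For two flights with the same $\alpha$ and $\beta$, let $\Delta(x,y)$ be
the sup-distance between the vectors
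\[
\Psi(x)=\big(x,\,Tx,\,\log h(x),\,\log h(Tx),\,
(\log\cl_\gamma(x))_\gamma\big)
\]
and $\Psi(y)$. The logarithms of $\tau$, $k$, $k_1$, $d^+$ and
$d^-\circ T$ are Lipschitz with respect to $\Delta$.

\begin{lemma}\label{lem-dist}
(a) If $\delta\le c$, a u-curve through $x$ of length $\delta\,d^+(x)$
is not cut by $T$, and $\Delta(x,y)\le C\delta$ for all its points $y$.

(b) Let $x$ and $y$ carry u-vectors and hit the same scatterers up to
time $j+1$. Let $\delta_i$ be the sum of the absolute differences of
$\log\tau$, $\log h_1$ and $\log k_1$ at $T^ix$ and $T^iy$. Then the
values of $\log R$, and those of $\log\Lambda$, at $T^jx$ and $T^jy$
differ by at most
\[
C\Lambda_0^{-j}+C\sum_{i\le j}\Lambda_0^{i-j}\delta_i .
\]
\end{lemma}

\proof \emph{(a)} It suffices to show $|d\Psi|\le C\,d\psi/d^+$ along the
curve, since $d^+$ is then Lipschitz and tends to zero at a cut. For the
first four components this follows from (\ref{mirror}). If the point of
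the flight closest to $\Sc_\gamma$ is interior, at distance $t$ from the
start, then
\[
|d\cl_\gamma|\le|t+f|\,d\psi\le
C(\dist(\Sc_\alpha,\Sc_\gamma)+\cl_\gamma)\,d\psi .
\]
If it is an endpoint, then $\cl_\gamma\ge\tau_m$ and
$|d\cl_\gamma|\le|dr|+|dr_1|$.

\emph{(b)} By (\ref{mirror}), $R_1=\tau_1+R/\Lambda$. The derivative of
$\log(R/\Lambda)$ with respect to $\log R$ is
$1/\Lambda\le1/\Lambda_0$, and with respect to $\log(k_1/h_1)$ it is at
most 1 in modulus. Iterate, starting from $R\asymp\tau$.
\qed

\subsection{Cutting}

We use the usual homogeneity strips $\{(j+1)^{-2}<h\le j^{-2}\}$,
$j\ge j_0$, and the central strip $\{h>j_0^{-2}\}$. A curve is
\emph{homogeneous} if it lies in one strip. The strips serve only in the
next two lemmas.

\begin{lemma}\label{lem-one}
One can choose $j_0$, $\delta_*>0$ and $\theta_1<1$ so that the
following holds. Let $W$ be a u-curve with $|W|\le\delta_*$. Let $W_i$
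be the maximal arcs of $W$ on which $T$ is continuous, and let $\ell_i$
be the distance between the two scatterers joined by the flights of
$W_i$. Then:
\begin{itemize}
\item[(a)] $\sum_i\ell_i^{-2}\le C$.
\item[(b)] $\sum_V\sup_{T^{-1}V}\Lambda^{-2}\le\theta_1$, where $V$
ranges over the homogeneous components of $TW$.
\item[(c)] For all $\eps>0$,
$|\{x\in W\mid\Lambda^s_1(x)\,d^-(Tx)\le\eps,\ h(x)\ge C\eps\}|\le C\eps$.
\end{itemize}
\end{lemma}

\proof Parametrize $W$ by $\psi$. Let $\tau^*=\tau+O(\delta_*)$ be the
length of the flight measured from a curve orthogonal to the rays, and
put $g=1/\tau^*$. On $W_i$ we have $\tau^*\asymp\ell_i$ and
$|d\tau^*/d\psi|=R\,|\cot\ph_1|$, with $\ph_1$ monotone. So $\tau^*$
decreases until the incidence is normal and increases afterwards; either
phase may be absent. At a cut $\tau^*$ jumps by at least $\tau_m$. The
arc on the nearer side ends in a tangency, and on that side $\tau^*$
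decreases as one moves away from the cut. Therefore every interior local
maximum of $g$ is a point of normal incidence.

Call $W_i$ \emph{grazing} if one of its ends is a tangency with the
scatterer that it hits, and \emph{framed} otherwise. Since
$|d\cos\ph_1|\asymp\ell_i\,d\psi$, on a grazing arc
\begin{equation}\label{graze}
h_1^2\le C\ell_i|W_i| .
\end{equation}
Call a grazing arc a \emph{peak} if it has a point of normal incidence.
For a peak, $1/\ell_i\le C|W_i|$.

Consider two consecutive framed arcs. Just after the first, $\tau^*$
jumps down and decreases. Just before the second it increases. So its
minimum between them is attained in a peak, and is smaller than its
value at the end of the first arc. It follows that
\begin{equation}\label{peaks}
\sum 1/\ell_i\le C|W|,
\end{equation}
where the sum is over all peaks and all framed arcs except the last. The
local maxima of $g$ thus have bounded sum, and
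\begin{equation}\label{bv}
\mathrm{Var}_W\,g\le C .
\end{equation}

The jump of $g$ at either end of $W_i$, if that end is a cut, is at
least $c\ell_i^{-2}$. Hence (\ref{bv}) gives \emph{(a)}.

For \emph{(b)}, the components in the non-central strips contribute at
most $Cj_0^{-3}$, by (\ref{mirror}) and \emph{(a)}. Each $TW_i$ has at
most one central component. By (\ref{graze}) and (\ref{peaks}) these
contribute at most $C|W|$, apart from the last framed arc, which
contributes at most $\Lambda_0^{-2}$. Take $j_0$ large and $\delta_*$
small.

For \emph{(c)} we may assume that $\eps$ is small. As
$\Lambda_1^s\asymp\tau/h$, a point of the set in question satisfies
either $h_1\le C\eps/\tau$, or
\[
\cl_\gamma\le C\eps\dist(\Sc_\beta,\Sc_\gamma)/\tau
\quad\mbox{for some }\gamma.
\]
The first condition selects a length at most $C\eps\ell_i^{-2}$ in
$W_i$, and \emph{(a)} applies. In the second case, let the point of the
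flight closest to $\Sc_\gamma$ be at distance $t$ from the start. Since
$\dist(\Sc_\beta,\Sc_\gamma)\le\tau-t+\cl_\gamma$, we get
$\cl_\gamma\le C\eps(\tau-t)/\tau$. In particular $t$ and $\tau-t$ are
at least $3\tau_m/4$. At distance $t$ the rays sweep sideways at a speed
$\asymp t$. So either $x$ is within $C\eps$ of an end of $W$, or there
is a $\psi'$ with $|\psi'-\psi|\le C\eps\,(1/t-1/\tau)$ whose ray is
stopped at distance at most $t+C\eps$. Then
\[
|\psi'-\psi|\le C\eps\,(g(\psi')-g(\psi)).
\]
Thus $\psi$ lies in an interval whose length is at most $C\eps$ times
the variation of $g$ on it. By the covering lemma for intervals and
(\ref{bv}), the union of these intervals has length at most $C\eps$.
\qed

\begin{lemma}\label{lem-n}
There is $\theta_0<1$ with the following property. Let $f_a\ge0$ be
functions indexed by $a\in2^{\Z}$, with $\int_Vf_a\le Ca$ for all narrow
u-curves $V$. Then, for all u-curves $W$, $n\ge1$ and $\eps>0$,
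\[
\int_W\ \sum_{a\le2\eps/\Lambda_n^s(x)}f_a(T^nx)\,dx\le C\theta_0^n\eps .
\]
\end{lemma}

\proof Split $W$ into boundedly many curves of length at most
$\delta_*$. At each iteration cut the images into homogeneous
components, and chop those longer than $\delta_*$ into pieces of length
between $\delta_*/2$ and $\delta_*$. On a homogeneous piece $V$, $\log h$
varies by at most $C|V|^{1/3}$. So Lemma \ref{lem-dist}\emph{(b)} shows
that $\Lambda_n\asymp\Lambda_V:=\inf_{T^{-n}V}\Lambda_n$ on the preimage
of each piece $V$ of generation $n$.

Put $Z_n=\sum_V\Lambda_V^{-2}$. The pieces of generation $n$ that result
from chopping satisfy $\Lambda_V^{-2}\le C\Lambda_0^{-n}|T^{-n}V|$. By
Lemma \ref{lem-one}\emph{(b)},
$Z_n\le\theta_1Z_{n-1}+C\Lambda_0^{-n}$. Hence $Z_n\le C\theta_0^n$ for
some $\theta_0<1$.

Omit the chopping at step $n$, and let $h_V=\inf_Vh$. By (\ref{area}),
$\Lambda^s_n\ge c\Lambda_Vh_V$ on $T^{-n}V$. So our integral is at most
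$C\eps\sum_V\Lambda_V^{-2}h_V^{-1}$. By (\ref{mirror}) and Lemma
\ref{lem-one}\emph{(a)}, the last sum is at most
$CZ_{n-1}\sum_jj^{-2}$.
\qed

\subsection{Regular arcs}

Fix $\theta<1$ larger than $\theta_0^{1/2}$, $1/\Lambda_0$ and $1/2$.
Define
\[
\rho^s_n(x)=\theta^n\Lambda^s_n(x)\,d^-(T^nx),\qquad
\rho^s=\inf_{n\ge1}\rho^s_n,\qquad\rho^u=\rho^s\circ\iota .
\]
Thus $\rho^u(x)=\inf_{n\ge1}\theta^n\Lambda_n(T^{-n}x)\,d^+(T^{-n}x)$, so
\begin{equation}\label{decay}
\rho^u(Tx)\le\theta\Lambda_1(x)\rho^u(x),\qquad \rho^u\le Ch .
\end{equation}
A narrow curve meets $\{h\le C\eps\}$ in length $O(\eps)$. So Lemma
\ref{lem-n} applies, at time $n-1$, to the indicators of the sets
$\{\Lambda^s_1\,d^-\circ T\le a\}$, by Lemma \ref{lem-one}\emph{(c)}. We
obtain
\begin{equation}\label{short}
|W\cap\{\rho^s_n<\eps\}|\le C\theta^n\eps,\qquad
|W\cap\{\rho^s<\eps\}|\le C_1\eps
\end{equation}
for every u-curve $W$ that is narrow or lies in $\{h\ge C\eps\}$. The
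same holds for $\rho^u$ on s-curves. Here and below we use time-reversed
statements without comment.

\begin{lemma}\label{lem-arc}
The unstable manifold through $x$ contains the arc of radius
$c_0\rho^u(x)$ centered at $x$, called the \textbf{regular arc} of $x$.
If $y$ lies on it at distance $\delta\rho^u(x)$ from $x$, then for
$n\ge1$
\[
|T^{-n}x-T^{-n}y|\le C\delta\theta^nd^+(T^{-n}x),\qquad
\Delta(T^{-n}x,T^{-n}y)\le C\delta\theta^n .
\]
The slope of the arc, its conditional density, and each term of the
infimum defining $\rho^u$ change by a factor $1+O(\delta)$ from $x$ to
$y$.
\end{lemma}

\proof Take a narrow curve through $T^{-m}x$ of length
$\delta\rho^u(x)/\Lambda_m(T^{-m}x)$ and iterate it. As long as the
distortion is bounded, its length at time $-n$ is at most
$C\delta\theta^nd^+(T^{-n}x)$. By Lemma \ref{lem-dist}\emph{(a)} it is
then not cut, and its points are $C\delta\theta^n$-close in the sense of
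$\Delta$. These numbers have sum $O(\delta)$, so Lemma
\ref{lem-dist}\emph{(b)} keeps the distortion bounded when $\delta$ is
small, and the induction continues to time 0. As $m\to\infty$ the curves
converge to an arc of unstable manifold, as in the usual construction
\cite[\S4.11]{cm}. The last assertion follows from Lemma
\ref{lem-dist}\emph{(b)} applied to the infinite past, from
(\ref{mirror}) and from Theorem \ref{thm-known}\emph{(b)}.
\qed

\section{A square function}\label{sec-square}

Almost every $x\in\ps$ is uniquely of the form $T^ty$ with $y\in\ps_D$
and $0\le t<N(y)$. We identify each unstable manifold of $\ps_D$ with
$[0,1]$ by means of its normalized conditional measure. On it we
consider the function $w=u-\one_{\ps_o}$, extended by zero to $\R$. The
basic observation is that $u(T^ty)-w(y)$ \emph{is constant along the
unstable manifold of $T^ty$}, because it is determined by the scatterers
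hit up to time $t$.

We use two dyadic grids on $\R$, the standard one and its translate by
$1/3$. An interval of length at most $2^{-j}/4$, $j\ge0$, lies in an
interval of generation $j$ of one of them. For each grid let $w_j$ be
the difference between the conditional expectations of $w$ at
generations $j+1$ and $j$. By orthogonality,
\begin{equation}\label{bessel}
\int_{\ps_D}\sum_{j\ge0}w_j^2\,d\mu\le\Va .
\end{equation}

Let $p_t(y)=|dy/d\psi|$, where $d\psi$ is the length element at $T^ty$.
For $t\ge0$, let $\sigma_t(y)$ be the least $j$ such that the interval
of generation $j$ containing $y$ has a point $y'$ with
$2^{-j}\le c_1\rho^u(T^ty')p_t(y')$. This is a stopping time. By Lemma
\ref{lem-arc}, if $c_1$ is small, $T^t$ maps that interval into the
regular arc of each point of its image, and
\[
2^{-\sigma_t(y)}\asymp\rho^u(T^ty)\,p_t(y).
\]
By (\ref{decay}), the right-hand side shrinks at least by the factor
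$\theta$ at each step, and $\sigma_t$ is non-decreasing in $t$.

For $x=T^ty$ with $t<N(y)$, and $a>0$, let $\kappa(x,a)$ be the integer
part of $-\log_2(a\,p_t(y))$. Let $n(j,x)$ be the integer $n\ge0$ with
$\sigma_{t+n}\le j<\sigma_{t+n+1}$, and $\infty$ if $j<\sigma_t$. With
$\lambda=\theta^{1/16}$, set
\[
S(x,a)=\sum_{\rm grids}\ \sum_{j\ge0}
\big(\lambda^{|j-\kappa(x,a)|}+\lambda^{n(j,x)}\big)\,w_j(y)^2 .
\]
Multiplying $a$ by a constant changes $S$ by a bounded factor.

\subsection{Oscillation on a segment}

A \emph{segment} is an arc $I$ of unstable manifold with center $x$ and
radius $b\le c_2\rho^u(x)$. We write $\hat I$ for the concentric arc of
radius $C_2b$, and $\av{\cdot}_I$ for the mean with respect to the
conditional measure. The constant $C_2$ is large, and $c_2$ is so small
that $\hat I$ lies well inside the regular arc of $x$. Put
\[
\osc I=\inf_{L\ge1}\ \av{L^4}_{\hat I}^{1/4}\,
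\av{S(\cdot,b)/L^2}_{\hat I}^{1/2},
\]
where $L$ ranges over functions on $\hat I$.

Two points $y,z\in I$ are \emph{$m$-near} if $|y-z|\le2^{-m/2}b$ and
$T^m$ maps the arc between them into the regular arc of $T^my$. A
function $\phi:I\to[0,K]$ is \emph{$K$-admissible} if, for each $m$,
there is a set $X_m\subset I$ of relative measure at most
$K\theta^{m/4}$ such that
\[
|\phi(y)-\phi(z)|\le K\theta^{m/4}\quad
\mbox{for all $m$-near }y,z\notin X_m .
\]

\begin{lemma}\label{lem-osc}
If $\phi$ is $K$-admissible, then
$|\av{u\phi}_I-\av u_I\av\phi_I|\le C_K\osc I$.
\end{lemma}

\proof Pull $I$ back to $[0,1]$ by $T^{-t}$. In one of the grids it lies
in an interval $J$ of comparable length, contained in the pull-back of
$\hat I$. The generation $\kappa$ of $J$ is at least $\sigma_t$, and
equals $\kappa(\cdot,b)+O(1)$ on $J$. All norms below refer to the
normalized measure on $J$. Put $\tilde\phi=(\phi-\av\phi_I)\one_I$. We
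must estimate
\[
\av{w\tilde\phi}_J=\sum_{j\ge\kappa}\av{w_j\tilde\phi_j}_J .
\]

Consider the stopping times $\nu_m=\max(\kappa+m,\sigma_{t+m})$. For
large $m$, any two points of an atom of $\nu_m$ contained in $I$ are
$m$-near. The atoms containing an end of $I$ have relative measure at
most $2^{1-m}$. So $\tilde\phi$ minus its conditional expectation at
$\nu_m$ is bounded and has $L^1$ norm at most $C_K\theta^{m/4}$. Its
$L^4$ norm is therefore at most $C_K\lambda^m$.

Write $S_m(w)^2=\sum_{\nu_m\le j<\nu_{m+1}}w_j^2$. The martingale square
function is bounded in $L^4$ \cite{b}, so
$\|S_m(\tilde\phi)\|_4\le C_K\lambda^m$. Hence
\[
|\av{w\tilde\phi}_J|\le
\sum_m\|S_m(w)/L\|_2\,\|L\|_4\,\|S_m(\tilde\phi)\|_4
\le C_K\|L\|_4\Big(\sum_m\lambda^m\|S_m(w)/L\|_2^2\Big)^{1/2}.
\]
If $\nu_m\le j<\nu_{m+1}$, then $j-\kappa\le m$ or $n(j,\cdot)\le m$.
Thus $\sum_m\lambda^mS_m(w)^2\le CS(\cdot,b)$.
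\qed

Indicators of arcs are admissible. So, if $I'\subset I$ is an arc of
comparable length,
\begin{equation}\label{sub}
|\av u_{I'}-\av u_I|\le C\osc I .
\end{equation}
If $I'$ is a segment, also $\osc I'\le C\osc I$. Both constants depend on
the ratio of the lengths.

\subsection{Summing over places and scales}

For dyadic $a\le1$, divide both coordinates of each $\ps_\alpha$ into
$1/a$ equal parts. We call the resulting rectangles $Q$ \emph{squares of
size $a$}. Let $Q^*$ be the $Ca$-neighborhood of $Q$ in $\ps_\alpha$,
with $C$ large. The density of $\mu$ on $Q^*$ is at most $C\mu(Q)/a^2$,
and it is comparable to $\mu(Q)/a^2$ where $h\ge ca$.

By (\ref{short}) and Fubini's theorem, we can fix $c_3$ such that
$\rho^u\ge2c_3a$ on at least half of the measure of each square of size
$a$. Let $a(x)$ be the largest dyadic $a\le1$ with $c_3a\le\rho^u(x)$.
Then $a(x)\asymp\rho^u(x)$. For $Q$ of size $a$ define
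\[
\omega(Q)=\frac1{\mu(Q)}\int_{Q\cap\{a(x)\le a\}}
\Big(\frac a{a(x)}\Big)^{1/2}d\mu,\qquad
\omega(x,a)=\sum_{Q^*\ni x}\omega(Q),
\]
the sum being over squares of size $a$. By (\ref{short}), the function
$(a/a(x))^{1/2}\one_{a(x)\le a}$ has integral at most $Ca$ on every
narrow s-curve $V$. Cover the $Ca$-neighborhood of $V$ by vertical
translates of a prolongation of $V$. Fubini's theorem gives
\begin{equation}\label{omega}
\omega\le C,\qquad\int_V\omega(\cdot,a)\le Ca .
\end{equation}
Next set
\[
L(x,a)=1+\sum_{a'\le a}\omega(x,a')+
\sum_{n\ge1}\sum_{a'}\omega(T^{-n}x,a'),
\]
where the last sum is over dyadic $a'\le1$ with
$a/2\le a'\Lambda_n(T^{-n}x)\le2a$. All terms are bounded. By
(\ref{omega}) and Lemma \ref{lem-n}, their means over $Q^*$ are at most
$Ca'/a$ in the first sum and $C\theta_0^n$ in the second. Minkowski's
inequality yields
\begin{equation}\label{L4}
\int_{Q^*}L(\cdot,a)^4\,d\mu\le C\mu(Q).
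\end{equation}
Finally, let
\[
e(Q)^2=\frac1{\mu(Q)}\int_{Q^*}\frac{S(\cdot,a)}{L(\cdot,a)^2}\,d\mu .
\]

\begin{lemma}\label{lem-sum}
$\displaystyle\int S(x,a(x))\,d\mu+\sum_Q\omega(Q)\mu(Q)\,e(Q)^2\le C\,\Va$.
\end{lemma}

\proof The second term equals $\sum_a\int\omega S/L^2\,d\mu$. Write both
terms as integrals over $y\in\ps_D$ of sums over $t<N(y)$. By
(\ref{bessel}) it suffices to bound the total coefficient of each
$w_j(y)^2$.

We have $\sum_t\lambda^{n(j,T^ty)}\le C$, since $t+n(j,T^ty)$ does not
depend on $t$ when it is finite. Also, $\kappa(T^ty,a(T^ty))$ differs by
$O(1)$ from a sequence whose increments are at least $\log_2(1/\theta)$.
This settles the first term.

For the second we use the fact that
$\sum_i\omega_i\,(1+\sum_{i'\le i}\omega_{i'})^{-2}\le1$ for non-negative
numbers $\omega_i$. By the first sum in the definition of $L$, the sum
of $\omega/L^2$ over all $a$, at fixed $t$, is at most 1. By the second,
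so is its sum over the pairs $(t,a)$ with a fixed value of
$\kappa(T^ty,a)$. Indeed, there is at most one such $a$ for each $t$,
and $L$ includes the $\omega$'s of all the earlier pairs. These two
bounds control the weights $\lambda^{n(j,\cdot)}$ and
$\lambda^{|j-\kappa|}$, respectively.
\qed

Averaging along unstable manifolds, and using (\ref{L4}) and Chebyshev's
inequality, we get one more fact. Given $\eta,\delta>0$, the segments
$I$ of radius $\eta a$ with $\hat I\subset Q^*$ satisfy
\begin{equation}\label{cheb}
\osc I\le C_{\eta,\delta}\,e(Q),
\end{equation}
except when their center lies in a set of measure at most
$\delta\mu(Q)$.

\section{Hopf chains}\label{sec-hopf}

\subsection{One link}

Fix $C_3$ large. If $\rho^s(x)\ge C_3\ell$, then by Lemma \ref{lem-arc}
the stable manifold of $x$ extends for a distance $\ell$ on both sides,
and each $\rho^s_n$ varies by at most a factor 2 along this arc.

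\begin{definition}
Two segments $I,I'$ of radius $b$ are \textbf{$\ell$-linked} if:
\begin{itemize}
\item[(a)] For every $x\in I$ with $\rho^s(x)\ge C_3\ell$, the stable
manifold of $x$ meets $\hat I'$ within distance $\ell$, at a point $x'$
called the partner of $x$. The same holds with $I$ and $I'$ exchanged.
\item[(b)] The points of the middle half of $I$ that have
$\rho^s\ge8C_3\ell$, and a partner in the middle half of $I'$, fill a
length at least $cb$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem-link}
If $I,I'$ are $\ell$-linked, then
$|\av u_I-\av u_{I'}|\le C(\osc I+\osc I')$, where $C$ also depends on
$\ell/b$.
\end{lemma}

\proof Let $\chi$ be the piecewise linear function equal to 0 below
$2C_3\ell$ and to 1 above $4C_3\ell$. Let $\zeta$ be piecewise linear on
$\hat I$, equal to 1 on the middle half of $I$ and to 0 off $I$. Define
$\zeta'$ likewise. Set
\[
\phi(x)=\chi(\rho^s(x))\,\chi(\rho^s(x'))\,\zeta(x)\,\zeta'(x'),
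\]
and $\phi(x)=0$ if $\rho^s(x)<C_3\ell$. Transport the measure
$\av{\phi\,\cdot}_I$ by the holonomy, and write the result as
$\av{\phi'\,\cdot}_{I'}$. Partners have the same future itinerary, so
\[
\av{u\phi}_I=\av{u\phi'}_{I'},\qquad\av\phi_I=\av{\phi'}_{I'}\ge c .
\]
By Lemma \ref{lem-osc} it is enough to prove that $\phi$ and $\phi'$ are
admissible. Now $\phi'(x')$ is $\phi(x)$ divided by the Jacobian
$\mathcal J$ of the holonomy with respect to the normalized conditional
measures. The roles of $I$ and $I'$ are otherwise symmetric. So it
suffices to treat $\phi$, and to show that $\log\mathcal J$ is bounded
and has the same regularity.

Let $X_m$ be the subset of $I$ where $\rho^s_n<8C_3\ell$ for some
$n>m/4$. By (\ref{short}) it has relative measure $O(\theta^{m/4})$. Let
$m$ be large and let $y,z\notin X_m$ be $m$-near. By Lemma
\ref{lem-arc},
\begin{equation}\label{near}
\Delta(T^jy,T^jz)\le C\theta^{m-j}\qquad(0\le j<m).
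\end{equation}
By the reversed Lemma \ref{lem-dist}\emph{(b)},
$\rho^s_n(y)/\rho^s_n(z)=1+O(\theta^{m/2})$ for $n\le m/4$. Thus
$\chi(\rho^s)$ differs by $O(\theta^{m/2})$ at $y$ and $z$. We may assume
that $\phi$ is non-zero at one of the two points. Then both have
$\rho^s\ge C_3\ell$, so they have partners $y',z'$, and
\begin{equation}\label{partner}
\Delta(T^jy,T^jy')+\Delta(T^jz,T^jz')\le C\theta^j\qquad(j\ge0).
\end{equation}

We claim that (\ref{near}) also holds for $y',z'$. These two points hit
the same scatterers up to time $m$. Their orbits stay within a small
constant of each other, since $c_0$ and $1/C_3$ are small. The region
between two corresponding flights is too thin to contain a scatterer, so
by induction the arc $Z\subset\hat I'$ from $y'$ to $z'$ is not cut up
to time $m$. The images of $Z$ are monotone curves. Hence (\ref{near})
and (\ref{partner}) bound the numbers $\delta_j$ of Lemma
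\ref{lem-dist}\emph{(b)}, for $y$ and any point of $Z$, by
$C(\theta^j+\theta^{m-j})$. The expansion along $Z$ is therefore
comparable to that at $y$, over any time interval in $[0,m]$. Pulling
back from time $m$, we get
\[
|T^jZ|\le C\,|T^jy-T^jz|+
C\,\frac{|T^my-T^my'|+|T^mz-T^mz'|}{\Lambda_{m-j}(T^jy)} .
\]
The first term is $O(\theta^{m-j}d^+(T^jy))$ by Lemma \ref{lem-arc}. So
is the second, by (\ref{dpm}): its numerator is
$O(\theta^{m-j}d^-(T^{j+1}y))$ and its denominator is at least
$\Lambda_1(T^jy)$. Since $d^+(T^jy')\asymp d^+(T^jy)$, Lemma
\ref{lem-dist}\emph{(a)} proves the claim when $m-j$ is large. For
bounded $m-j$ it follows from (\ref{near}) and (\ref{partner}). The same
display with $j=0$ gives $|Z|\le C\theta^{m/2}b$.

It follows that $\chi(\rho^s)$ and $\zeta'$ differ by $O(\theta^{m/2})$
at $y'$ and $z'$. So does $\zeta$ at $y$ and $z$. Thus $\phi$ is
admissible.

By Theorem \ref{thm-known}\emph{(c)}, $\log\mathcal J(y)$ is the sum of
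the series
\[
\sum_{j\ge0}\big(\log\Lambda_1(T^jy)-\log\Lambda_1(T^jy')\big)
\]
and of the logarithm of a ratio of normalized densities. The latter is
bounded and varies by $O(\theta^{m/2})$ from $y$ to $z$, by Lemma
\ref{lem-arc}. The $j$-th term of the series is $O(\theta^j)$, by
(\ref{partner}) and Lemma \ref{lem-dist}\emph{(b)}. For $j\le m/2$,
compare instead $y$ with $z$, and $y'$ with $z'$. Use (\ref{near}) at
non-negative times and Lemma \ref{lem-arc} at negative times. The $j$-th
terms for $y$ and $z$ then differ by
$O(\theta^{m-j}+\theta^{m/2}\Lambda_0^{-j})$. Summing,
$\log\mathcal J(y)-\log\mathcal J(z)=O(\theta^{m/2})$.
\qed

\subsection{Chains in a square}

For $a\le a(x)$, let $I(x,a)$ be the segment of radius $c_2c_3a$
centered at $x$.

\begin{lemma}\label{lem-chain}
Let $Q$ be a square of size $a$, and let $I_i=I(x_i,a)$ with
$x_1,x_2\in Q$. Then
\[
|\av u_{I_1}-\av u_{I_2}|\le C(\osc I_1+\osc I_2+e(Q)).
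\]
\end{lemma}

\proof We choose large constants $K_1,K_2,K_3,K$ in this order, then a
small constant $\eta$, and set $b=\eta a$. A \emph{hub} is a segment of
radius $b$ whose center has $\rho^u\ge K_1^2b$. By (\ref{short}), we can
choose $K_2$ so that hub centers fill at least half of every narrow
s-curve of Euclidean length $K_2b$.

Distinct unstable manifolds do not cross, and this forces them to be
nearly parallel. Precisely, let two points with $\rho^u\ge M^2b$ be at
distance at most $M'b$. By Lemma \ref{lem-arc}, the slope of each of
their arcs of radius $Mb$ varies by $O(1/M)$. As the arcs do not cross,
their slopes differ by $O((1+M')/M)$. The same holds for stable
manifolds.

\smallskip
\emph{Step 1: few points are bad in both directions.}
Call a point $x$ with $h(x)\ge K^3b$ \emph{s-bad} if some u-curve in the
ball $B(x,Kb)$ meets $\{\rho^s<K^2b\}$ in length more than $b/K$. Define
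\emph{u-bad} by time reversal. We claim that the points of $\ps_\alpha$
that are both s-bad and u-bad can be covered by a number of balls of
radius $CKb$ that depends only on $K$.

Cut the cylinder open, and take a maximal $CKb$-separated family of such
points. If it has more than $n^2$ elements, the Erd\H os--Szekeres
theorem gives $n$ of them along which $r$ is non-decreasing and $\ph$ is
monotone. Say $\ph$ is non-decreasing. Join by straight lines the $n$
u-curves which show that these points are s-bad. For $C$ large the
result is a u-curve, since our cone is wider than the quadrant. By
(\ref{short}), $nb/K\le C_1K^2b$. If $\ph$ is non-increasing, use
s-curves. The claim follows.

\smallskip
\emph{Step 2: local chains.}
Suppose that $h(x)\ge K^3b$ and that $x$ is not bad in both directions.
We show that any two hubs centered in $B(x,3K_2b)$ are joined by a chain
of boundedly many linked hubs. Moreover, each intermediate center can be
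chosen freely in a set of area at least $c(K)b^2$.

Assume that $x$ is not u-bad. Two hubs whose centers are within $b/K_1$
stay within $\ell=Cb/K_1$ of each other, by the remark on parallelism.
If $K_1$ is large, they are $\ell$-linked by (\ref{short}). If $K$ is
large, hub centers fill half of each ball of radius $b/(4K_1)$ in
$B(x,Kb/2)$. Take a row of such balls between the two given centers.

Assume now that $x$ is not s-bad. The stable manifolds through the
points of $B(x,10K_2b)$ with $\rho^s\ge K_3^2b$ are parallel to one
direction $\mathbf e$, up to $O(K_2/K_3)$, over a length $K_3b$. For
$K_3$ large they deviate from straight lines in that direction by a
negligible fraction of $b$ within the ball. Take two hubs centered in
$B(x,5K_2b)$, whose centers differ by a vector within $cb$ of
$\R\mathbf e$. They satisfy condition \emph{(a)} with $\ell=K_3^2b$.
They satisfy \emph{(b)} too, if $K$ is large, because $x$ is not s-bad.
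Hub centers fill half of every parallelogram with a side of length
$K_2b$ along $\mathbf e$ and width $cb/3$. Take a row of such
parallelograms, centered on the line between the two given centers.

\smallskip
\emph{Step 3: conclusion.}
We have $h\ge ca$ on $I_1$ and $I_2$, by (\ref{decay}). Consider the
horizontal and vertical strips of width $O(Kb)$ through the balls of
Step 1. They meet $I_i$ in length at most $C(K)\,b$. So, for $\eta$
small, there is a point $z_i$ in the middle half of $I_i$ that lies in
no strip. It is the center of a hub contained in $I_i$.

The path from $z_1$ to $z_2$ made of one horizontal and one vertical
piece avoids the balls, stays within $Ca$ of $Q$, and has
$h\ge ca\ge K^3b$. Choose points along it at spacing $b$, and a hub
center within $2K_2b$ of each. Step 2 gives a chain of boundedly many
linked hubs from $z_1$ to $z_2$. By (\ref{cheb}) with $\delta$ small,
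all intermediate hubs can be chosen with $\osc\le Ce(Q)$. Apply Lemma
\ref{lem-link} along the chain, and (\ref{sub}) at its ends.
\qed

\proofof{Proposition \ref{prop-poin}}
Let $Q$ be a square of size $a$, and $Q'$ its parent if $a<1$. By the
choice of $c_3$ and by (\ref{cheb}), there is $x_Q\in Q$ with
$\rho^u(x_Q)\ge2c_3a$ such that
\[
\osc I(x_Q,a)\le Ce(Q),\qquad\osc I(x_Q,2a)\le Ce(Q'),
\]
the second condition being omitted if $a=1$. Let $m_Q$ be the mean of
$u$ on $I(x_Q,a)$. Lemma \ref{lem-chain} in $Q'$ and (\ref{sub}) give
$|m_Q-m_{Q'}|\le Ce(Q')$.

Partition $\ps$ into the images under $T^t$, $t<N$, of the standard
dyadic intervals of generation $\sigma_t+j_1$, where $j_1$ is a large
constant. The element containing $x$ is an arc of $I(x,a(x))$ of
comparable length. Let $H(x)$ be the mean of $u$ on it. Apply
(\ref{sub}), then Lemma \ref{lem-chain} in the square of size $a(x)$
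containing $x$, and then pass to successive parents. For
$x\in\ps_\beta$ this gives
\[
|H(x)-m_{\ps_\beta}|\le C\osc I(x,a(x))+
C\sum_{Q\ni x,\ a_Q\ge a(x)}e(Q),
\]
where $a_Q$ is the size of $Q$. The square of the last sum is at most
$C\sum(a_Q/a(x))^{1/2}e(Q)^2$. In $\osc I(x,a(x))$ take $L=1$, and
recall that $a(\cdot)$ varies by a bounded factor on a regular arc.
Integrating and using Lemma \ref{lem-sum},
\[
\sum_\beta\int_{\ps_\beta}(H-m_{\ps_\beta})^2\,d\mu\le
C\int S(x,a(x))\,d\mu+C\sum_Q\omega(Q)\mu(Q)\,e(Q)^2\le C\,\Va .
\]
Each set $T\ps_\alpha\cap\ps_\beta$ is a union of unstable manifolds, so
$u$ and $H$ have the same mean on it. By Jensen's inequality,
$\sum c_{\alpha\beta}(u_{\alpha\beta}-m_{\ps_\beta})^2\le C\,\Va$.
Replacing $m_{\ps_\beta}$ by the mean $u_\beta$ can only decrease the
sum.
\qed

\section{Examples}\label{sec-ex}

In this section constants may depend on the example.

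\subsection{Finite horizon and independent cells}

\begin{corollary}
Every LG with finite horizon that satisfies (\ref{geom}) is recurrent
and ergodic.
\end{corollary}

\proof Attach each scatterer to a nearest point of $\Z^2$. The total
conductance between two sites is bounded, and vanishes if they are far
apart. By Lemma \ref{lem-app} of the Appendix the network is recurrent.
Ergodicity follows from recurrence by \cite{l1}.
\qed

Now consider the ensemble of \cite{l2}, without its horizon condition.
The plane is tiled by the translates of a cell under a co-compact
lattice $\Gamma$. The cells receive i.i.d.\ configurations of
scatterers, and a fixed $\Gamma$-periodic family may be added. Empty
cells and infinite corridors are allowed.

\begin{corollary}
If all realizations satisfy (\ref{geom}), and the gas is not almost
surely empty, then it is almost surely recurrent.
\end{corollary}

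\proof Each scatterer contains a disc of radius $1/k_M$. So there are a
small disc $B$ and $p>0$ such that each $B+\gamma$, $\gamma\in\Gamma$,
is covered by a scatterer of the cell $\gamma$, or by a fixed one, with
probability $p$, independently. A straight segment that meets $j$ of
these discs is free with probability at most $(1-p)^j$.

Let $m$ be the Liouville measure on the unit tangent bundle of
$\R^2/\Gamma$. Bourgain, Golse and Wennberg \cite{bgw} proved that the
line elements whose forward segment of length $t$ misses a given
periodic array of discs have $m$-measure at most $C/t$. (Their lattice
is $\Z^2$; a linear map reduces our case to theirs.) Suppose a segment
of length $t$ meets at most $j$ discs, where $j+1\le ct$. Then at least
half of its points start a subsegment of length $t/(4j+4)$ that misses
all discs. By invariance of $m$ under straight motion and Markov's
inequality, such segments have measure at most $C(j+1)/t$. This bound is
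trivial for larger $j$. Summing against $(1-p)^j$, the expected measure
of the free segments of length $t$ is at most $C/t$.

Attach each scatterer to the cell containing its barycenter. Along the
first $t$ units of a flight longer than $2t$, every line element starts
a free segment of length $t$. By stationarity, the expected
$\mu$-measure of the flights longer than $2t$ that leave the scatterers
of one cell is at most $C/t^2$. So almost surely $c_{\alpha\infty}=0$
for all $\alpha$. Moreover, the expected conductance $\nu(z)$ between
the cells $0$ and $z$ satisfies the hypothesis of Lemma \ref{lem-app}.
The functions given by that lemma have expected energy tending to zero.
Hence all capacities vanish almost surely.
\qed

\subsection{Concentric rings}

Let $\mathcal P$ be the periodic gas of Section \ref{sec-main}. Fix $w$
so large that every segment of length $w-2$ meets one of its discs. Take
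radii $R_n$, with $R_1$ large and $R_{n+1}\ge R_n+2w$. The $n$-th
\emph{ring} consists of the discs of $\mathcal P$ with center in
$\{R_n\le|q|\le R_n+w\}$. We discard all other discs. No flight crosses
a ring, so every half-line meets a scatterer.

\begin{corollary}
This gas is recurrent if $\sum_n1/R_n=\infty$, and totally dissipative
otherwise.
\end{corollary}

\proof Only equal or consecutive rings are joined in the network. The
total conductance between rings $n$ and $n+1$ is at most $CR_n$. Test
functions that are constant on each ring give
$\cp(o)\le C/\sum_nR_n^{-1}$ for $o$ in the first ring.

Conversely, let $F$ be finitely supported, with $F_o=1$. Let $F_n(\xi)$
be its value at a disc of ring $n$ closest to the point with polar
coordinates $(R_n,\xi)$, and let $\bar F_n$ be the mean over $\xi$.
Consider the oriented lines that leave the circle $|q|=R_n+w+1$ at an
angle at most $\pi/4$ with the radius. Their Liouville measure is
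$\asymp R_n$. Each contains a flight from a disc $\alpha$ of ring $n$ to
a disc $\beta$ of ring $n+1$. These discs are at bounded distance from
the points where the line leaves that circle and the circle
$|q|=R_{n+1}-1$. By rotational symmetry, the polar angles $\xi,\xi'$ of
these two points are uniformly distributed.

Adjacent discs of a ring have conductance bounded below. So
$F_\alpha-F_n(\xi)$ and $F_\beta-F_{n+1}(\xi')$ are sums of boundedly
many differences of $F$ across such nearby edges. Integrating
$(F_n(\xi)-F_{n+1}(\xi'))^2$ over the lines gives
\[
R_n(\bar F_n-\bar F_{n+1})^2\le C\,\En_n ,
\]
where $\En_n$ is the energy of $F$ on the edges within rings $n$ and
$n+1$, and between them. Also $|1-\bar F_1|\le C\sqrt{\En(F)}$, and
$\bar F_n=0$ for large $n$. By the Cauchy--Schwarz inequality,
$1\le C\,\En(F)\,(1+\sum_nR_n^{-1})$. So $\cp(o)>0$ if the series
converges.
\qed

For instance, $R_n\sim n\log n$ gives a recurrent gas, and
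$R_n\sim n(\log n)^{1+\eps}$ a totally dissipative one.

\appendix
\section{Appendix: A lemma on networks}

The following standard fact is included for completeness.

\begin{lemma}\label{lem-app}
Let $\Gamma\subset\R^2$ be a co-compact lattice, and let $\nu\ge0$ be a
function on $\Gamma$ with $\sum_{|z|>t}\nu(z)\le Ct^{-2}$ for all $t>0$.
There are finitely supported functions $F^{(n)}$ with $F^{(n)}(0)=1$ and
\[
\sum_{\gamma,z\in\Gamma}\nu(z)
\big(F^{(n)}(\gamma+z)-F^{(n)}(\gamma)\big)^2\to0 .
\]
\end{lemma}

\proof Let $\chi$ be a Lipschitz function on $\R^2$, equal to 1 on the
unit disc and to 0 outside the disc of radius 2. Put
$H_n=\sum_{j\le n}1/j$, $s_j=1/(jH_n)$ and
$F^{(n)}=\sum_{j=1}^ns_j\,\chi(2^{-j}\,\cdot)$. Let $|z|\asymp2^i$,
$i\ge0$. For $j\ge i$, the increments of the functions
$\chi(2^{-j}\,\cdot)$ under translation by $z$ have $\ell^2$ norm
$O(2^i)$, and their supports have bounded overlap. For $j<i$, the
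functions themselves have norm $O(2^j)$. Hence
\[
\sum_\gamma\big(F^{(n)}(\gamma+z)-F^{(n)}(\gamma)\big)^2\le
C4^i\sum_{j\ge i}s_j^2+C2^i\sum_{j<i}2^js_j^2 .
\]
Multiply by $C4^{-i}$ and sum over $i$. The result is at most
$C\sum_jjs_j^2=C/H_n$.
\qed

\end{document}
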